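\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs,enumerate,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{facts}[theorem]{Facts}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\one}{\mathbf 1}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}

\begin{document}

\title{Computing Rademacher cotype with few vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gaussian cotype constants of an operator on an $n$-dimensional space can be computed, up to an absolute factor, with $n$ vectors. We prove the same for the Rademacher cotype constants, which answers a question recorded by Defant and Junge and by Talagrand. For operators of rank $n$ the Gaussian and Rademacher theories differ. In the case of cotype $2$ the loss incurred by using $n$ vectors has the exact order $(\log n)^{1/4}$, and $n\log n$ vectors are necessary and sufficient to avoid it. The loss is bounded if and only if the domain has finite cotype.
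\end{abstract}

\maketitle

\section{Introduction}

Let $U:X\to Y$ be an operator between Banach spaces and let $2\le q<\infty$. Inequalities of the form
\begin{equation}\label{eq:cotype}
\Big(\sum_{i=1}^m\|Ux_i\|^q\Big)^{1/q}\le C\Big(\E\Big\|\sum_{i=1}^m r_ix_i\Big\|^2\Big)^{1/2},\qquad x_1,\dots,x_m\in X,
\end{equation}
where $(r_i)_{i\geq1}$ is a Rademacher sequence, are among the basic tools of the local theory of Banach spaces. We denote the best constant in \eqref{eq:cotype} by $C_q^{(m)}(U)$. The Rademacher cotype $q$ constant of $U$ is $C_q(U)=\sup_mC_q^{(m)}(U)$. It is natural to ask how large $m$ has to be before this supremum is essentially attained.

In 1979 Tomczak-Jaegermann \cite{TJ} proved that $n$ vectors determine the $2$-summing norm of an operator of rank $n$ up to an absolute factor. By her theorem and its extension to $(q,2)$-summing norms, the same is true of the Gaussian cotype constants (see \cite{DJ}). Other summing norms were studied in \cite{DJ}, \cite{JS}, \cite{KT} and \cite{Sz}. The Gaussian argument rests on rotation invariance, and whether $n$ vectors suffice for the Rademacher cotype in dimension $n$ remained open (see the introduction of \cite{DJ} and \cite[Chapter 16]{Tal}).

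Defant and Junge \cite[Theorem 3]{DJ} showed that $n(c\log n)^{q/(q-2)}$ vectors suffice for the identity of an $n$-dimensional space if $q>2$. For the identity one can also pass through $(q,1)$-summing norms, using \cite{KT} and \cite{Tal92}, but this route breaks down at $q=2$. For $q=2$ and operators on an $n$-dimensional space, Talagrand \cite[Chapter 16]{Tal} obtained a bound of order $n\log n\log\log n$. Wu \cite{Wu} has recently shown that $C_2(U)$ is not controlled by the Gaussian cotype constant and the $(2,1)$-summing norm together, so the problem does not reduce to these two quantities.

Our first result settles the question.

\begin{theorem}\label{thm:main}
There is an absolute constant $K$ such that for all $q\in[2,\infty)$ and every operator $U:X\to Y$ with $\dim X\le n$,
\[C_q(U)\le K\,C_q^{(n)}(U).\]
\end{theorem}

The identity of $\ell^\infty_n$ shows that $o(n)$ vectors do not suffice for any fixed $q$. In contrast with the Gaussian case, the dimension of the domain cannot be replaced by the rank. For a nonzero Banach space $X$ and integers $n,k\ge1$ put
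\[\Delta_X(n,k)=\sup\Big\{\frac{C_2(U)}{C_2^{(kn)}(U)}:\ U\text{ is an operator on $X$ with }1\le\operatorname{rank}U\le n\Big\},\]
where the target space is arbitrary.

\begin{theorem}\label{thm:rank}
There is an absolute constant $K$ such that for every nonzero Banach space $X$ and all $n,k\ge1$,
\[\Delta_X(n,k)\le K\Big(1+\Big(\frac{\log n}{k}\Big)^{1/4}\Big).\]
If $X$ does not have finite cotype, the reverse inequality holds with $K$ replaced by $1/K$.
\end{theorem}

Thus the number of vectors needed for operators of rank $n$ has the exact order $n\log n$. In Section \ref{sec:R} we deduce that $\sup_n\Delta_X(n,1)<\infty$ characterizes finite cotype, and we give the corresponding statement for $R$-bounds.

The lower bound in Theorem \ref{thm:rank} is built on the method by which Kwapie\'n, Veraar and Weis \cite{KVW} separated $R$-boundedness from $\gamma$-boundedness. They identify the $R$-bound of a family of functionals with a cotype $2$ constant. They then group the test vectors according to the functional which is applied to them, and extract independent diagonal terms whose maximum gains a logarithm. Finally they transfer the example from $\ell^\infty_N$ by the Maurey--Pisier theorem. They trace the logarithmic gain to Montgomery-Smith's thesis. We apply the grouping argument to blocks of coordinates and to Rademacher sums (Lemma \ref{lem:diagonal}), and combine it with a matrix of low rank whose rows are spread over many scales.

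Theorem \ref{thm:main}, which also enters the upper bound in Theorem \ref{thm:rank}, needs different tools and is proved in Section \ref{sec:main}. We select and rescale $O(n)$ of the given vectors, and compare the two Rademacher averages by means of the theorem of Bednorz and Lata{\l}a \cite{BL}. The selection step is a relative of the linear-size sparsification theorems of Batson, Spielman and Srivastava \cite{BSS} for $\ell^2$ and of Reis and Rothvoss \cite{RR} for $\ell^1$; see also \cite{Sim} for $0<p\le2$. We need a one-sided estimate for a function which is not homogeneous, and we prove it directly. The use of translations of a trigonometric sum in that proof was suggested by the character symmetry argument of Basu, Kothari, Meka and Tudose \cite{BKMT}.

\section{Preliminaries}

All spaces are real. Let $(r_i)_{i\geq1}$ be a Rademacher sequence and $(\gamma_i)_{i\geq1}$ a standard Gaussian sequence. We regard $r=(r_i)_{i=1}^m$ and $\gamma=(\gamma_i)_{i=1}^m$ as random vectors in $\R^m$, and write
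\[\|(x_i)\|_{\Rad}=\Big(\E\Big\|\sum_ir_ix_i\Big\|^2\Big)^{1/2}.\]
The symbols $\lesssim$ and $\eqsim$ refer to absolute constants, unless a subscript indicates otherwise.

\begin{facts}\label{facts}
The following can be found in \cite{DJT} and \cite{LT}.
\begin{enumerate}[(i)]
\item $\|(x_i)\|_{\Rad}\eqsim\E\|\sum r_ix_i\|\lesssim\E\|\sum\gamma_ix_i\|$. If $X$ has finite cotype, then also $\E\|\sum\gamma_ix_i\|\lesssim_X\|(x_i)\|_{\Rad}$.
\item If $|\lambda_i|\le1$ for all $i$, then $\|(\lambda_ix_i)\|_{\Rad}\le\|(x_i)\|_{\Rad}$.
\end{enumerate}
\end{facts}

Splitting $kn$ vectors into $k$ groups and using (ii) gives
\begin{equation}\label{eq:split}
C_q^{(kn)}(U)\le k^{1/q}C_q^{(n)}(U).
\end{equation}

For a nonempty bounded set $T\subseteq\R^m$ put $b(T)=\E\sup_{t\in T}\lb r,t\rb$ and $g(T)=\E\sup_{t\in T}\lb\gamma,t\rb$. If $\|P\|\le1$ on $\ell^2_m$, then $g(PT)\le g(T)$ by the Sudakov--Fernique inequality. We use four further results.

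\begin{theorem}[Bednorz--Lata{\l}a \cite{BL}]\label{thm:BL}
Every nonempty bounded $T\subseteq\R^m$ is contained in a sum $T_1+T_2$ with $\sup_{t\in T_1}\|t\|_1\lesssim b(T)$ and $g(T_2)\lesssim b(T)$.
\end{theorem}

\begin{theorem}[Talagrand, see {\cite[Chapter 2]{Tal}}]\label{thm:MM}
Every nonempty finite $T\subseteq\R^m$ has successively finer partitions $(\mathcal A_k)_{k\ge0}$ with $|\mathcal A_0|=1$, $|\mathcal A_k|\le2^{2^k}$ and
\[\sup_{t\in T}\sum_{k\ge0}2^{k/2}\operatorname{diam}A_k(t)\lesssim g(T).\]
Here $A_k(t)$ is the cell of $\mathcal A_k$ containing $t$, and the diameter is Euclidean.
\end{theorem}

\begin{theorem}[Montgomery-Smith \cite{MS}]\label{thm:MS}
There is an absolute constant $\kappa\ge1$ such that for all nonzero $c\in\R^m$ and $t>0$,
\[\P\big(\lb r,c\rb>\kappa^{-1}K_{1,2}(c,t)\big)\ge\kappa^{-1}e^{-\kappa t^2},\qquad K_{1,2}(c,t)=\min_{c=c'+c''}\big(\|c'\|_1+t\|c''\|_2\big).\]
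\end{theorem}

\begin{theorem}[Maurey--Pisier \cite{MP}, in the form of {\cite[Corollary 2.5]{KVW}}]\label{thm:MP}
If $X$ does not have finite cotype, then for each $N$ there are operators $J:\ell^\infty_N\to X$ and $Q:X\to\ell^\infty_N$ with $\|J\|\le1$, $\|Q\|\le2$ and $QJ=\mathrm{id}$.
\end{theorem}

For $B:\ell^\infty_m\to Y$ and $p\in\{1,2\}$, the $(2,p)$-summing norm $\pi_{2,p}(B)$ is the best constant $C$ in
\[\Big(\sum_j\|Bx_j\|^2\Big)^{1/2}\le C\max_{i\le m}\Big(\sum_j|x_j(i)|^p\Big)^{1/p}.\]
As usual, $\pi_2=\pi_{2,2}$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We work with the functions
\[\phi(u)=(1+u^2)^{1/4}-1,\qquad h(u)=\min\{u^2,|u|^{1/2}\},\qquad u\in\R.\]
Note that $\phi\eqsim h$. Since $\phi$ is a concave function of $u^2$ which vanishes at $0$, we have $\phi(\sqrt2u)\le2\phi(u)$.

The first lemma produces fractional signs. They are read off at the minimum of a random trigonometric sum.

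\begin{lemma}\label{lem:cos}
There is an absolute constant $K_1\geq1$ with the following property. Let $0<\eps\le1$, $n\geq1$ and $m\ge K_1\eps^{-4}n$. Let $E\subseteq\R^m$ be a subspace of dimension at most $n$, let $F\subseteq\{1,\dots,m\}$ and let $v,w\in[-1,1]^m$. Then there is $\sigma\in[-1,1]^m$, supported in $F$, such that
\begin{equation}\label{eq:cos1}
\sum_{i=1}^m\sigma_i\phi(u_i)\le K_1\eps\sum_{i=1}^m\phi(u_i),\qquad u\in E,
\end{equation}
and
\begin{equation}\label{eq:cos2}
\|\sigma\|_2^2\ge\tfrac12|F|-3\eps m,\qquad\lb\sigma,v\rb\ge-5\eps m,\qquad\lb\sigma,w\rb\ge-5\eps m.
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho(u)=\log(1+u^2)$. For $\theta\in[0,2\pi)^m$ let $t\in E$ be a point where the coercive function
\[\Psi(t)=\sum_{i\in F}\cos(\theta_i+t_i)+\eps\sum_{i=1}^m\rho(t_i)\]
attains its minimum on $E$. Put $\sigma_i=\cos(\theta_i+t_i)$ for $i\in F$ and $\sigma_i=0$ otherwise. We show that \eqref{eq:cos1} holds for every $\theta$, and that \eqref{eq:cos2} holds for some $\theta$.

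For real $a,u$ one has
\[(1+(a+u)^2)(1+(a-u)^2)=|(1+\mathrm ia)^2+u^2|^2\le(1+a^2)^2(1+u^2)^2,\]
that is, $\rho(a+u)+\rho(a-u)-2\rho(a)\le2\rho(u)$. Hence the inequality $\Psi(t+u)+\Psi(t-u)-2\Psi(t)\ge0$ gives
\[\sum_i\sigma_i(1-\cos u_i)\le\eps\sum_i\rho(u_i),\qquad u\in E.\]
Replace $u$ by $\sqrt{2\tau}\,\gamma_1u$, where $\tau>0$, and take expectations. By the concavity of the logarithm,
\[\sum_i\sigma_i(1-e^{-\tau u_i^2})\le\eps\sum_i\log(1+2\tau u_i^2).\]
We integrate this against $e^{-\tau}\tau^{-5/4}\,d\tau$. For real $u$,
\begin{align*}
\int_0^\infty(1-e^{-\tau u^2})e^{-\tau}\tau^{-5/4}\,d\tau&=\phi(u)\int_0^\infty(1-e^{-\tau})\tau^{-5/4}\,d\tau,\\
\int_0^\infty\log(1+2\tau u^2)e^{-\tau}\tau^{-5/4}\,d\tau&\lesssim h(u).
\end{align*}
In the second line the bound $u^2$ comes from $\log(1+s)\le s$. The bound $|u|^{1/2}$ comes from dropping $e^{-\tau}$ and rescaling $\tau$. This proves \eqref{eq:cos1}.

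Since $\Psi(t)\le\Psi(0)$, the minimizer belongs to the set
\[D=\Big\{t\in E:\ \sum_i\rho(t_i)\le2m/\eps\Big\},\]
which does not depend on $\theta$. Let $R=\exp(\eps^{-2})$. A point of $D$ has at most $\eps m$ coordinates of modulus larger than $R$. Let $J=\lfloor R/\eps\rfloor+1$, and classify the points of $D$ according to which of the $H=m(2J+1)$ inequalities
\[t_i\ge j\eps,\qquad 1\le i\le m,\quad j\in\mathbb Z,\ |j|\le J,\]
they satisfy. By the usual count of the cells of a hyperplane arrangement, there are at most $\sum_{l\le n}\binom Hl\le(eH/n)^n$ classes. Choose one point from each. We obtain $D_0\subseteq D$ with
\[\log|D_0|\lesssim n\big(\log(m/n)+\eps^{-2}\big)\]
such that for each $t\in D$ there is $z\in D_0$ with
\begin{equation}\label{eq:net}
\sum_i\min\{1,|t_i-z_i|\}\le2\eps m.
\end{equation}

Now let the $\theta_i$ be independent and uniformly distributed. For fixed $z$, Hoeffding's inequality shows that each of the sums
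\[\sum_{i\in F}\cos(2\theta_i+2z_i),\qquad\sum_{i\in F}v_i\cos(\theta_i+z_i),\qquad\sum_{i\in F}w_i\cos(\theta_i+z_i)\]
is less than $-\eps m$ with probability at most $e^{-\eps^2m/2}$. If $K_1$ is large enough, then $3|D_0|e^{-\eps^2m/2}<1$. We may therefore fix $\theta$ for which all three sums are at least $-\eps m$ for all $z\in D_0$. By \eqref{eq:net}, they are at least $-5\eps m$ at every point of $D$, and in particular at the minimizer. Since $2\sigma_i^2=1+\cos(2\theta_i+2t_i)$ for $i\in F$, this gives \eqref{eq:cos2}.
\end{proof}

We round these fractional signs by a walk in the cube, as in the partial colouring method of discrepancy theory (cf.\ \cite{LM}).

\begin{lemma}\label{lem:half}
There is an absolute constant $K_2$ with the following property. Let $E\subseteq\R^m$ be a subspace of dimension at most $n$, let $w\in[0,1]^m$ and put $\delta=K_2(n/m)^{1/12}$. Then there is $I\subseteq\{1,\dots,m\}$ such that
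\[2|I|\le(1+\delta)m,\qquad2\sum_{i\in I}w_i\ge\sum_{i=1}^mw_i-\delta m,\qquad2\sum_{i\in I}\phi(u_i)\le(1+\delta)\sum_{i=1}^m\phi(u_i)\quad(u\in E).\]
\end{lemma}

\begin{proof}
Add the vector $(1,\dots,1)$ to $E$. The dimension is then at most $2n$, and the first assertion becomes a special case of the third. Let $\eta=(2K_1n/m)^{1/12}$ and $\eps=\eta^3$. If $\eta>1/52$, then $I=\emptyset$ works for large $K_2$. So assume $\eta\le1/52$.

Start with $s=0\in[-1,1]^m$. As long as $F=\{i:|s_i|\le1-\eta\}$ has at least $\eta m$ elements, apply Lemma \ref{lem:cos} with $v=s$ and replace $s$ by $s+\eta\sigma$. The new point is in $[-1,1]^m$, and $\|s\|_2^2$ increases by at least
\[-10\eta\eps m+\eta^2(\tfrac12\eta m-3\eps m)\ge\tfrac14\eta^3m.\]
Thus there are at most $4\eta^{-3}$ steps. The final point satisfies
\[\lb s,w\rb\ge-20\eta m,\qquad\sum_is_i\phi(u_i)\le4K_1\eta\sum_i\phi(u_i)\quad(u\in E),\]
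and $|s_i|>1-\eta$ for all but at most $\eta m$ indices. Let $I=\{i:s_i>1-\eta\}$. Since $1+s_i\ge0$ for all $i$,
\[(2-\eta)\sum_{i\in I}\phi(u_i)\le\sum_i(1+s_i)\phi(u_i)\le(1+4K_1\eta)\sum_i\phi(u_i).\]
Moreover,
\[2\sum_{i\in I}w_i\ge\sum_i(1+s_i)w_i-3\eta m\ge\sum_iw_i-23\eta m.\qedhere\]
\end{proof}

\begin{proposition}\label{prop:select}
There is an absolute constant $K_3$ with the following property. Let $E\subseteq\R^m$ be a subspace of dimension at most $n$ and let $w_1,\dots,w_m\ge0$. Then there are $a_1,\dots,a_m\in\{0\}\cup[1,\infty)$, at most $K_3n$ of them nonzero, such that
\begin{equation}\label{eq:select}
\sum_ia_i^2w_i\ge\frac12\sum_iw_i,\qquad\sum_i\phi(a_iu_i)\le2\sum_i\phi(u_i)\quad(u\in E).
\end{equation}
\end{proposition}

\begin{proof}
We may assume $w\ne0$. Start with $a_i=1$ for all $i$. Suppose that the current sequence $a$ has $M>K_3n$ nonzero terms, and put $W=\sum_ia_i^2w_i$. Let $J$ consist of $\lceil M/2\rceil$ indices in the support of $a$ with the smallest values of $a_i^2w_i$. Then $a_i^2w_i\le2W/M$ for $i\in J$. Apply Lemma \ref{lem:half} to the subspace $\{(a_iu_i)_{i\in J}:u\in E\}$ and the weights $(Ma_i^2w_i/2W)_{i\in J}$. It gives a set $I\subseteq J$, with $\delta\le K_2(2n/M)^{1/12}$. Multiply $a_i$ by $\sqrt2$ for $i\in I$ and by $0$ for $i\in J\setminus I$.

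If $K_3$ is large, the new support has at most $0.9M$ elements. The new value of $W$ is at least $(1-2\delta)W$. Since $\phi(\sqrt2u)\le2\phi(u)$, the sum $\sum_i\phi(a_iu_i)$ is multiplied by at most $1+\delta$, for every $u\in E$.

Repeat this until $M\le K_3n$. The values of $M$ decrease geometrically, so the sum of all the numbers $\delta$ is $\lesssim K_3^{-1/12}$. For large $K_3$ this sum is at most $1/4$, and \eqref{eq:select} follows.
\end{proof}

Next we pass from the deterministic inequality in \eqref{eq:select} to Rademacher averages. The second step of the proof follows Talagrand's method of splitting a chain coordinatewise into an $\ell^1$ part and a subgaussian part (see \cite[Chapter 5]{Tal}). For $a,u\in\R^m$ we write $au=(a_iu_i)_{i=1}^m$.

\begin{proposition}\label{prop:compare}
Let $E\subseteq\R^m$ be a subspace and let $a\in\R^m$ satisfy $\sum_i\phi(a_iu_i)\le2\sum_i\phi(u_i)$ for all $u\in E$. Then $b(aT)\lesssim b(T)$ for every nonempty bounded $T\subseteq E$.
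\end{proposition}

\begin{proof}
For $k\ge0$ and $u\in\R^m$ define
\[N_k(u)=\inf\Big\{\tau>0:\ \sum_ih(u_i/\tau)\le2^k\Big\}.\]
These quantities decrease in $k$. We have $h(u+v)\le4h(u)+4h(v)$, and $h(u/A)\le A^{-1/2}h(u)$ for $A\ge1$. Together with $\phi\eqsim h$ this gives
\begin{equation}\label{eq:N1}
N_k(u+v)\lesssim N_k(u)+N_k(v)\quad(u,v\in\R^m),\qquad N_k(au)\lesssim N_k(u)\quad(u\in E).
\end{equation}
The definition also yields $\|u\|_\infty\le N_0(u)$ and
\begin{equation}\label{eq:N2}
|\{i:|u_i|>N_k(u)\}|\le2^k,\qquad\sum_{i:\,|u_i|\le N_k(u)}u_i^2\le2^kN_k(u)^2.
\end{equation}
Finally,
\begin{equation}\label{eq:N3}
N_k(u)\le2^{-k/2}\|u\|_2,\qquad\sum_{k\ge0}2^kN_k(u)\le6\|u\|_1.
\end{equation}
The first of these follows from $h(u)\le u^2$. For the second, note that $N_k(u)>\tau$ implies $2^k<\sum_ih(u_i/\tau)$, so that
\[\sum_k2^kN_k(u)=\int_0^\infty\sum_k2^k\one_{\{N_k(u)>\tau\}}\,d\tau\le2\int_0^\infty\sum_ih(u_i/\tau)\,d\tau=6\|u\|_1.\]

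\emph{Step 1: approximation inside $T$.} We may assume that $T$ is finite. By Theorem \ref{thm:BL}, write each $t\in T$ as $t'+t''$, where $\|t'\|_1\lesssim b(T)$ and $g(\{t'':t\in T\})\lesssim b(T)$. Apply Theorem \ref{thm:MM} to $\{t'':t\in T\}$ and pull the partitions back to $T$. For all large $k$ we may replace the $k$-th partition by the partition into singletons. Let $d_k(t)$ be the diameter of $\{s'':s\in A_k(t)\}$.

In each cell of the $k$-th partition choose a point $s$ which minimizes $N_k(s')$, and let $p_k(t)$ be the point chosen in $A_k(t)$. By \eqref{eq:N1} and \eqref{eq:N3},
\[N_k(t-p_k(t))\lesssim N_k(t')+2^{-k/2}d_k(t).\]
Since $t-p_k(t)\in E$, the numbers $\tau_k(t)=N_k\big(a(t-p_k(t))\big)$ satisfy
\begin{equation}\label{eq:tau}
\sum_{k\ge0}2^k\tau_k(t)\lesssim b(T),\qquad t\in T.
\end{equation}

\emph{Step 2: chaining.} We suppress the dependence on $t$. Put $z_k=a(t-p_k(t))$, which is zero for large $k$. For $k\ge1$ put
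\[f_k=z_{k-1}-z_k=a(p_k(t)-p_{k-1}(t)),\qquad\delta_k=N_k(f_k)\lesssim\tau_{k-1}+\tau_k.\]
Let $S_0=\emptyset$ and $S_k=S_{k-1}\cup\{i:|f_k(i)|>\delta_k\}$, so that $|S_k\setminus S_{k-1}|\le2^k$. Telescoping in each coordinate gives
\[z_0=\sum_{k\ge1}e_k+y,\qquad e_k=f_k\one_{S_k^c},\qquad y=\sum_{k\ge1}z_{k-1}\one_{S_k\setminus S_{k-1}}.\]

We first estimate $\|y\|_1$. Let $i\in S_k\setminus S_{k-1}$. The coordinates with $|z_{k-1}(i)|\le\tau_{k-1}$ contribute at most $\sum_k2^k\tau_{k-1}$ in total. For any other such $i$, let $l$ be the least index with $|z_l(i)|>\tau_l$. Then $1\le l\le k-1$, because $\|z_0\|_\infty\le\tau_0$. Since $i\notin S_{k-1}$,
\[|z_{k-1}(i)|\le|z_{l-1}(i)|+\sum_{j=l}^{k-1}|f_j(i)|\le\tau_{l-1}+\sum_{j\ge l}\delta_j.\]
By \eqref{eq:N2}, each $l$ occurs for at most $2^l$ coordinates. Hence \eqref{eq:tau} gives
\[\|y\|_1\le2\sum_{l\ge1}2^l\tau_{l-1}+2\sum_{j\ge1}2^j\delta_j\lesssim b(T).\]

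The vector $e_k$ depends only on the cell $A_k(t)$, so it takes at most $2^{2^k}$ values as $t$ varies. By \eqref{eq:N2}, $\|e_k\|_2\le2^{k/2}\delta_k$. Let $Z$ be the supremum of $|\lb r,e_k\rb|/(2^{k/2}\|e_k\|_2)$ over all $k$ and $t$ with $e_k\ne0$. Then
\[\P(Z>s)\le2\sum_{k\ge1}2^{2^k}\exp(-2^{k-1}s^2),\]
and therefore $\E Z\lesssim1$. For all $t\in T$,
\[\lb r,at-ap_0(t)\rb\le Z\sum_{k\ge1}2^k\delta_k+\|y\|_1\lesssim(Z+1)\,b(T).\]
The point $p_0(t)$ does not depend on $t$. Taking the supremum over $t$ and then the expectation completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $x_1,\dots,x_m\in X$. Apply Proposition \ref{prop:select} with
\[E=\{(\lb x_i,x^*\rb)_{i=1}^m:x^*\in X^*\},\qquad w_i=\|Ux_i\|^q.\]
Let $T\subseteq E$ be the image of the unit ball of $X^*$. Then $b(T)=\E\|\sum r_ix_i\|$ and $b(aT)=\E\|\sum r_ia_ix_i\|$. Proposition \ref{prop:compare} and Facts \ref{facts} give $\|(a_ix_i)\|_{\Rad}\lesssim\|(x_i)\|_{\Rad}$. Since $a_i^q\ge a_i^2$ and at most $K_3n$ of the $a_i$ are nonzero, \eqref{eq:split} yields
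\[\Big(\frac12\sum_i\|Ux_i\|^q\Big)^{1/q}\le\Big(\sum_i\|U(a_ix_i)\|^q\Big)^{1/q}\lesssim\lceil K_3\rceil^{1/q}C_q^{(n)}(U)\|(x_i)\|_{\Rad}.\]
As $q\ge2$, the resulting constant is absolute.
\end{proof}

\section{Rank versus dimension}\label{sec:rank}

For the upper bound in Theorem \ref{thm:rank} we replace the test vectors by linear combinations which span a space of dimension at most $n$. The following lemma is a form of the reweighting theorem of Cohen, Lee, Musco, Musco, Peng and Sidford \cite{CLMMPS}. We include a proof.

\begin{lemma}\label{lem:weight}
Let $y_1,\dots,y_m\in\R^n$ and let $s\ge1$ be an integer. There are $\lambda_1,\dots,\lambda_m\in[0,1]$, at most $sn$ of them different from $1$, and a symmetric $m\times m$ matrix $0\le P\le\mathrm{id}$ of rank at most $n$, such that
\[P_{jj}\le1/s,\qquad\sum_iP_{ij}\lambda_iy_i=\lambda_jy_j,\qquad1\le j\le m.\]
\end{lemma}

\begin{proof}
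Fix $\delta>0$ and let $G(\mu)=\delta\,\mathrm{id}+\sum_i\mu_iy_iy_i^{\mathsf T}$. The function $\log\det G(\mu)-s^{-1}\sum_i\log\mu_i$ attains its minimum on $(0,1]^m$. At a minimizer, $\mu_iy_i^{\mathsf T}G(\mu)^{-1}y_i\le1/s$ for all $i$, with equality if $\mu_i<1$.

Put $\lambda_i=\mu_i^{1/2}$, let $Z$ be the matrix with columns $\lambda_iy_i$, and let $P=Z^{\mathsf T}(\delta+ZZ^{\mathsf T})^{-1}Z$. Then $0\le P\le\mathrm{id}$, $\operatorname{rank}P\le n$ and $P_{ii}\le1/s$, with equality if $\lambda_i<1$. Since $\operatorname{tr}P\le n$, at most $sn$ of the $\lambda_i$ differ from $1$. Moreover $\|Z-ZP\|=\|\delta(\delta+ZZ^{\mathsf T})^{-1}Z\|\le\delta^{1/2}$. Now let $\delta\downarrow0$ along a sequence for which $(\lambda,P)$ converges.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:rank}]
Let $\operatorname{rank}U\le n$, $c=C_2^{(kn)}(U)$ and $\|(x_i)_{i=1}^m\|_{\Rad}\le1$. Identify the range of $U$ linearly with a subspace of $\R^n$, and apply Lemma \ref{lem:weight} to $y_i=Ux_i$. The vectors $z_j=\sum_iP_{ij}\lambda_ix_i$ span a space of dimension at most $n$, and $Uz_j=\lambda_jUx_j$. By \eqref{eq:split}, and by Theorem \ref{thm:main} applied to the restriction of $U$ to this span,
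\begin{equation}\label{eq:headtail}
\sum_j\|Ux_j\|^2\le\sum_{j:\,\lambda_j\ne1}\|Ux_j\|^2+\sum_j\|Uz_j\|^2\lesssim c^2\big(\lceil s/k\rceil+\|(z_j)\|_{\Rad}^2\big).
\end{equation}

The set $T=\{(\lambda_i\lb x_i,x^*\rb)_{i=1}^m:\|x^*\|\le1\}$ has $b(T)\le1$. Decomposing it by Theorem \ref{thm:BL}, we find
\[\|(z_j)\|_{\Rad}\lesssim\E\sup_{t\in T}\lb P\gamma,t\rb\le\E\|P\gamma\|_\infty\sup_{t\in T_1}\|t\|_1+g(PT_2)\lesssim\E\|P\gamma\|_\infty+1.\]
The variance of $(P\gamma)_i$ is at most $P_{ii}\le1/s$, and $\sum_iP_{ii}\le n$. With $p=2+\log(sn)$ this gives
\[\E\|P\gamma\|_\infty\le\sqrt p\,\Big(\sum_iP_{ii}^{p/2}\Big)^{1/p}\le\sqrt{p/s}\,(sn)^{1/p}\le e\sqrt{p/s}.\]
So the right-hand side of \eqref{eq:headtail} is $\lesssim c^2(1+s/k+(\log n)/s)$. Take $s=1+\lfloor\sqrt{k\log n}\rfloor$.
\end{proof}

We turn to the lower bound. For $B:\ell^\infty_m\to\ell^\infty_m$ let $B^{\oplus M}$ be the block diagonal operator on $\ell^\infty_M(\ell^\infty_m)=\ell^\infty_{Mm}$ with $M$ copies of $B$. The next lemma adapts the proof of \cite[Lemma 3.4]{KVW}.

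\begin{lemma}\label{lem:diagonal}
For $M\ge2$,
\[C_2(B^{\oplus M})^2\lesssim M\Big(\pi_{2,1}(B)^2+\frac{\pi_2(B)^2}{\log M}\Big).\]
\end{lemma}

\begin{proof}
Let $x_j=(x_{j,l})_{l=1}^M$, with $x_{j,l}\in\ell^\infty_m$, be finitely many vectors with $\|(x_j)\|_{\Rad}\le1$. Partition the indices $j$ into sets $J_1,\dots,J_M$ such that $\|B^{\oplus M}x_j\|=\|Bx_{j,l}\|$ for $j\in J_l$. We have to estimate $\sum_l\Sigma_l$, where $\Sigma_l=\sum_{j\in J_l}\|Bx_{j,l}\|^2$. Since $\sum_j|x_{j,l}(i)|^2\le1$ for all $l$ and $i$, we always have
\begin{equation}\label{eq:trivial}
\Sigma_l\le\pi_2(B)^2.
\end{equation}
This proves the lemma for $M\le\kappa^4$, with $\kappa$ as in Theorem \ref{thm:MS}. Assume $M>\kappa^4$.

The random vectors $\Gamma_l=\sum_{j\in J_l}r_jx_j$ are independent and symmetric. Let $\Gamma_{l,l}$ be the $l$-th block of $\Gamma_l$, and let $\xi_l=\|\Gamma_{l,l}\|_\infty$. Let $(\epsilon_l)_{l=1}^M$ be a further independent Rademacher sequence, and let $D_\epsilon$ be the isometry which multiplies the $l$-th block by $\epsilon_l$. Then
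\[(\Gamma_{l,l})_{l=1}^M=\E_\epsilon D_\epsilon\Big(\sum_l\epsilon_l\Gamma_l\Big),\qquad\text{so}\qquad\E\max_l\xi_l\le\E\Big\|\sum_l\epsilon_l\Gamma_l\Big\|\le1.\]
By independence $\prod_l\P(\xi_l\le2)\ge1/2$, and hence $\sum_l\P(\xi_l>2)\le\log2$. Thus $\P(\xi_l>2)\le M^{-1/2}$ for all but at most $\sqrt M$ values of $l$. By \eqref{eq:trivial}, the exceptional values contribute at most $\sqrt M\,\pi_2(B)^2\lesssim M\pi_2(B)^2/\log M$.

Fix a nonexceptional $l$, and let $t^2=(\log M)/(4\kappa)$. Then $\kappa^{-1}e^{-\kappa t^2}>M^{-1/2}$. For every $i\le m$, Theorem \ref{thm:MS} therefore gives $K_{1,2}\big((x_{j,l}(i))_{j\in J_l},t\big)\le2\kappa$. Decomposing each coordinate separately, we can write $x_{j,l}=y_j+z_j$ for $j\in J_l$, with
\[\max_i\sum_{j\in J_l}|y_j(i)|\lesssim1,\qquad\max_i\sum_{j\in J_l}|z_j(i)|^2\lesssim\frac1{\log M}.\]
It follows that $\Sigma_l\lesssim\pi_{2,1}(B)^2+\pi_2(B)^2/\log M$. Summing over $l$ completes the proof.
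\end{proof}

We now construct a perturbation of the identity which has low rank. As in Jameson's examples \cite{Jam}, spreading mass over many scales makes the $(2,1)$-summing norm much smaller than the $2$-summing norm.

\begin{lemma}\label{lem:matrix}
Let $p$ be an odd prime and let $k,L$ be positive integers with $kL\ge p^2$. Put $m=p^22^L$. There is an operator $B$ on $\ell^\infty_m$ whose matrix has zero diagonal, such that
\[\operatorname{rank}(\mathrm{id}+B)\le2p\,2^L,\qquad\pi_{2,1}(B)^2\lesssim mk/p,\qquad\pi_2(B)^2\le mp.\]
\end{lemma}

\begin{proof}
For $\alpha=(\alpha_1,\alpha_2)\in\mathbb Z_p^2$ consider the quadratic phase vector
\[v_\alpha=p^{-1/2}\big(e^{2\pi\mathrm i(\alpha_1x^2+\alpha_2x)/p}\big)_{x\in\mathbb Z_p}\in\mathbb C^p=\R^{2p},\]
familiar from mutually unbiased bases \cite{WF}. These are unit vectors. By the evaluation of Gauss sums, their real inner products satisfy $|\lb v_\alpha,v_\beta\rb|\le p^{-1/2}$ for $\alpha\ne\beta$. Choose a map $l:\mathbb Z_p^2\to\{1,\dots,L\}$ which takes each value at most $k$ times. Let
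\[H=\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix},\qquad O_\alpha=H^{\otimes l(\alpha)}\otimes\mathrm{id}_2^{\otimes(L-l(\alpha))}.\]
Each $O_\alpha$ is symmetric and orthogonal. If $|l(\alpha)-l(\beta)|=\nu$, then every row of $O_\alpha O_\beta$ has exactly $2^\nu$ nonzero entries, all of modulus $2^{-\nu/2}$.

Let $A$ be the block matrix $(\lb v_\alpha,v_\beta\rb O_\alpha O_\beta)_{\alpha,\beta}$. It is the Gram matrix of the $m$ vectors $v_\alpha\otimes O_\alpha e_\omega$, $1\le\omega\le2^L$, in $\R^{2p}\otimes\R^{2^L}$. Hence its rank is at most $2p\,2^L$. Its diagonal blocks are identities. Put $B=A-\mathrm{id}$.

Each row of $B$ has squared Euclidean norm at most $p^2\cdot p^{-1}=p$. Thus $\|Bx\|_\infty^2\le p\|x\|_2^2$, and $\pi_2(B)^2\le mp$.

The nonzero entries of a row $(B_{ji})_i$ fall into groups indexed by $\nu\ge0$. The $\nu$-th group has at most $2k2^\nu$ entries, each of modulus at most $p^{-1/2}2^{-\nu/2}$. For every set $S$ of columns we obtain
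\[\sum_{i\in S}|B_{ji}|\le p^{-1/2}\sum_{\nu\ge0}\min\{2^{-\nu/2}|S|,\,2k2^{\nu/2}\}\lesssim(k|S|/p)^{1/2}.\]
By the Cauchy--Schwarz inequality,
\[\|Bx\|_\infty\lesssim(k/p)^{1/2}\int_0^{\|x\|_\infty}|\{i:|x(i)|>\tau\}|^{1/2}\,d\tau\le(k/p)^{1/2}\|x\|_\infty^{1/2}\|x\|_1^{1/2}.\]
If $\max_i\sum_j|x_j(i)|\le1$, it follows that $\sum_j\|Bx_j\|_\infty^2\lesssim(k/p)\sum_j\|x_j\|_1\le mk/p$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:rank}]
Since $\Delta_X(n,k)\ge1$, we may assume $\log n\ge1000k$. By Bertrand's postulate there is a prime $p$ with
\[\tfrac18\sqrt{k\log n}\le p\le\tfrac14\sqrt{k\log n}.\]
In particular $p\ge3k$. Let $L=\lceil p^2/k\rceil$. Then $p\le L\le\frac18\log n$, so $2p\,4^L\le8^L\le n$. Put $M=\lfloor n/(2p\,2^L)\rfloor$, and let $m$ and $B$ be as in Lemma \ref{lem:matrix}. We have
\[M\ge2^L,\qquad pn/4\le Mm\le pn/2.\]
The operator $U=(\mathrm{id}+B)^{\oplus M}$ on $\ell^\infty_{Mm}$ has rank at most $n$. Its diagonal entries equal $1$, so testing on the unit vector basis gives
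\begin{equation}\label{eq:large}
C_2(U)\ge(Mm)^{1/2}\ge\tfrac12(pn)^{1/2}.
\end{equation}
On the other hand $\log M\gtrsim p^2/k$, and Lemmas \ref{lem:diagonal} and \ref{lem:matrix} yield
\[C_2(B^{\oplus M})^2\lesssim M\Big(\frac{mk}p+\frac{mp}{\log M}\Big)\lesssim kn.\]
Since $C_2^{(kn)}(\mathrm{id})\le(kn)^{1/2}$ in every space,
\begin{equation}\label{eq:small}
C_2^{(kn)}(U)\le C_2^{(kn)}(\mathrm{id})+C_2(B^{\oplus M})\lesssim(kn)^{1/2}.
\end{equation}

Now suppose that $X$ does not have finite cotype, and take $J$ and $Q$ from Theorem \ref{thm:MP} with $N=Mm$. The operator $UQ$ on $X$ has rank at most $n$. It satisfies $C_2(UQ)\ge C_2(UQJ)=C_2(U)$ and $C_2^{(kn)}(UQ)\le2C_2^{(kn)}(U)$. By \eqref{eq:large} and \eqref{eq:small},
\[\Delta_X(n,k)\gtrsim(p/k)^{1/2}\gtrsim\Big(\frac{\log n}k\Big)^{1/4}.\qedhere\]
\end{proof}

\begin{remark}
Defant and Junge \cite[Theorem 1]{DJ} proved that $n(1+\log n)$ vectors suffice to compute the $(2,1)$-summing norm of an operator of rank $n$. Their lower bounds do not cover this borderline case. The operator $U$ above shows that their order is optimal. Indeed, the unit vector basis gives $\pi_{2,1}(U)\ge\frac12(pn)^{1/2}$, while the $(2,1)$-summing norm computed with $kn$ vectors is at most $C_2^{(kn)}(U)\lesssim(kn)^{1/2}$.
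\end{remark}

\section{Finite cotype and $R$-boundedness}\label{sec:R}

For a bounded family $\mathscr T\subseteq X^*$, let $\mathcal R^{(m)}(\mathscr T)$ be the best constant $C$ in
\[\Big(\E\Big|\sum_{i=1}^mr_iT_ix_i\Big|^2\Big)^{1/2}\le C\|(x_i)_{i=1}^m\|_{\Rad},\qquad T_i\in\mathscr T,\quad x_i\in X.\]
The $R$-bound of $\mathscr T$ is $\mathcal R(\mathscr T)=\sup_m\mathcal R^{(m)}(\mathscr T)$. The following characterization is a counterpart of \cite[Theorem 1.1]{KVW}.

\begin{theorem}\label{thm:char}
For a nonzero Banach space $X$ the following are equivalent:
\begin{enumerate}[(i)]
\item There is a constant $C$ such that $\mathcal R(\mathscr T)\le C\,\mathcal R^{(n)}(\mathscr T)$ for all $n$ and all bounded $\mathscr T\subseteq X^*$ with $\dim\operatorname{span}\mathscr T\le n$.
\item There is a constant $C$ such that $C_2(U)\le C\,C_2^{(n)}(U)$ for all $n$ and all operators $U$ on $X$ of rank at most $n$.
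\item $X$ has finite cotype.
\end{enumerate}
If these conditions fail, the best constants in {\rm(i)} and {\rm(ii)} for a given $n\ge2$ are $\eqsim(\log n)^{1/4}$.
\end{theorem}

\begin{proof}
(i) $\Leftrightarrow$ (ii): We use the identification of \cite[Lemma 2.10]{KVW}, keeping track of the number of vectors. Define $A:X\to\ell^\infty(\mathscr T)$ by $Ax=(Tx)_{T\in\mathscr T}$. The rank of $A$ is $\dim\operatorname{span}\mathscr T$, and
\[\sup_{T_1,\dots,T_m\in\mathscr T}\E\Big|\sum_{i=1}^mr_iT_ix_i\Big|^2=\sum_{i=1}^m\|Ax_i\|^2.\]
Thus $\mathcal R^{(m)}(\mathscr T)=C_2^{(m)}(A)$ for all $m$. Conversely, given $U:X\to Y$, the family $\mathscr T=\{U^*y^*:\|y^*\|\le1\}$ satisfies $\|Ax\|=\|Ux\|$ for all $x$. So for each $n$ the best constants in (i) and (ii) both equal $\Delta_X(n,1)$.

(ii) $\Rightarrow$ (iii) and the final assertion follow from Theorem \ref{thm:rank} with $k=1$.

(iii) $\Rightarrow$ (ii): This is the classical Gaussian argument. Given $x_1,\dots,x_m\in X$, let $P$ be the orthogonal projection of $\R^m$ onto the orthogonal complement of $\{c:\sum_ic_iUx_i=0\}$. The vectors $z_j=\sum_iP_{ij}x_i$ span a space of dimension at most $n$, and $Uz_j=Ux_j$. By Facts \ref{facts},
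\[\|(z_j)\|_{\Rad}\lesssim\E\Big\|\sum_i(P\gamma)_ix_i\Big\|\le\E\Big\|\sum_i\gamma_ix_i\Big\|\lesssim_X\|(x_i)\|_{\Rad}.\]
Now apply Theorem \ref{thm:main} to the restriction of $U$ to the span of the $z_j$.
\end{proof}

\end{document}
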